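\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\def\RR{\mathbb R}
\def\ep{\epsilon}
\def\lb{\lambda}
\def\vp{\varphi}
\def\jv{\langle v\rangle}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\cH{\mathcal H}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\cL{\mathcal L}
\def\M{\mathcal M}
\def\cO{\mathcal O}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\fa{\mathfrak a}
\def\fp{\mathfrak p}
\def\fk{\mathfrak k}
\def\Dp{D_\parallel}

\begin{document}

\title{The Energy Principle for a Hot Plasma in a Tokamak}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

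\begin{abstract}
We study a collisionless plasma, governed by the relativistic Vlasov-Maxwell system, which is confined by poloidal and toroidal magnetic fields inside a conducting torus. The perturbations are not required to be axisymmetric. For each toroidal mode number we prove that, as the Larmor radius tends to zero, the unstable eigenvalues converge with their multiplicities to those of a self-adjoint problem, whose quadratic form is the energy of Kruskal and Oberman. The sign of that energy therefore decides whether there is an instability on the Alfv\'en time scale. As an application we obtain the Kruskal-Shafranov kink instability in tokamaks that have no axisymmetric growing mode.
\end{abstract}

\tableofcontents

\section{Introduction}

Whether a magnetic field can hold a hot plasma in place is a basic question of fusion research. In practice it is examined by means of an energy principle: an equilibrium is declared unstable if some displacement makes a quadratic form $\delta W$ negative. Such a form was derived from ideal magnetohydrodynamics (MHD) in \cite{BFKK}. Its collisionless version is due to Kruskal and Oberman \cite{KO} and to Rosenbluth and Rostoker \cite{RR}, and rests on a formal expansion in the Larmor radius. Here we prove that the collisionless principle correctly predicts the fast instabilities of the underlying kinetic equations in a tokamak.

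Those equations are the relativistic Vlasov-Maxwell system
\begin{equation}\label{RVM}
\begin{gathered}
\partial_tf^\pm+\hat v\cdot\nabla_xf^\pm\pm\frac1\ep(E+\hat v\times B)\cdot\nabla_vf^\pm=0,\\
\partial_tE-\curl B=-j,\qquad \partial_tB+\curl E=0,\qquad \dv E=\rho,\qquad \dv B=0,\\
(\rho,j)=\frac1\ep\sum q\int_{\RR^3}(1,\hat v)f\,dv .
\end{gathered}
\end{equation}
The ions and electrons have distributions $f^\pm$, charges $q=\pm1$ and arbitrary masses $m_\pm>0$. A particle of momentum $v$ has energy $\jv=\sqrt{m_\pm^2+|v|^2}$ and velocity $\hat v=v/\jv$. We usually omit the label $\pm$, and $\sum$ without an index is the sum over the two species. The vessel $\Omega$ is a smooth bounded solid torus of revolution, at a positive distance from its axis. Its wall is a perfect conductor: $E\times\nu=0$ on $\partial\Omega$, where $\nu$ is the normal.

The parameter $\ep$ is the ratio of the Larmor radius to the size of the vessel. Rescaling $t$ and $x$ turns \eqref{RVM} into the system with $\ep=1$ in the large torus $\ep^{-1}\Omega$. In the units of \eqref{RVM}, a particle gyrates in a time of order $\ep$, while an Alfv\'en wave crosses the plasma in a time of order one. \emph{Our aim is to determine the instabilities that grow on this second time scale.}

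Sharp criteria for the spectral stability of inhomogeneous Vlasov-Maxwell equilibria were found by Lin and Strauss \cite{LS1,LS2}. Nguyen and Strauss extended them to a disk \cite{NS1} and to a solid torus \cite{NS2}, and Zhang \cite{Zh} to general axisymmetric vessels. Lin \cite{Lin} gave them a Hamiltonian form, which Holmer and Zhang \cite{HZ} have recently applied to pinches, including screw pinches. Related results on nonlinear stability and on instability are in \cite{Guo} and \cite{BH}. In all of these works the perturbation shares a symmetry with the equilibrium. Moreover, the equilibria of \cite{NS2}, which is our starting point, have no toroidal magnetic field and are bounded by a reflecting wall.

Kink modes, which limit the current that a tokamak can carry, break the symmetry. For such perturbations the canonical momentum of a particle is no longer conserved, and in general there are perturbations of negative energy whether or not the plasma is unstable \cite{MP}. So the methods just cited do not apply. On the other hand, the mathematical theory of the guiding-center limit (e.g., \cite{FS,Bos,FR,CIP}) concerns the initial-value problem on bounded time intervals, and does not locate eigenvalues. To our knowledge, the energy principle has not previously been derived rigorously from the Vlasov-Maxwell system. The setting is described in the next three subsections, and the theorems in the fourth.

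\subsection{Toroidal modes}

We use cylindrical coordinates $(R,\vp,z)$ with unit vectors $e_R,e_\vp,e_z$. A function or vector field has \emph{mode number} $n\in\mathbb Z$ if, when $x$, $v$ and the field are written in cylindrical components, it depends on $\vp$ through the factor $e^{in\vp}$. The equilibria will be axisymmetric, so that different mode numbers decouple in the linearized system. Every perturbation is a sum of such modes.

We fix $n$. Unless stated otherwise, all spaces consist of complex functions of mode number $n$, and constants may depend on $n$ but not on $\ep$. The dot and cross products are bilinear. The inner product and norm of $L^2(\Omega)$ are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$.

\subsection{Equilibria}

The equilibrium fields are
\[
E^\ep=-\ep\nabla\phi_\ep,\qquad B^\ep=\nabla\psi_\ep\times\nabla\vp+I\nabla\vp ,
\]
with $\phi_\ep,\psi_\ep$ axisymmetric. The constant $I\neq0$ is the strength of the toroidal field. The quantities
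\[
e=\jv+q\phi_\ep,\qquad p=\psi_\ep+q\ep Rv_\vp
\]
are conserved along trajectories, and the distributions are $\mu^\pm(e,p)$. We assume that $\mu^\pm\in C^\infty(\RR^2)$ and that, for some $e_*$ and some $\vartheta>1/2$,
\begin{equation}\label{mu}
\begin{gathered}
\mu\ge0,\qquad \mu_e\le0,\qquad \mu=0\ \text{ if }p\le0\text{ or }e\ge e_*,\qquad |\mu_p|\le C|\mu_e|^\vartheta\ \text{ on bounded sets},\\
\int\mu^+(\jv,s)\,dv=\int\mu^-(\jv,s)\,dv>0\qquad\text{for } s>0 .
\end{gathered}
\end{equation}
The second line is charge neutrality. The pressure profile is
\[
P(s)=\frac13\sum\int v\cdot\hat v\,\mu(\jv,s)\,dv .
\]
Every smooth nondecreasing $P$ that vanishes exactly for $s\le0$ arises in this way; see Section \ref{sec-ex}.

With $\Delta^*=R^2\dv(R^{-2}\nabla)$, the stationary Maxwell equations are
\begin{equation}\label{equil}
-\ep\Delta\phi_\ep=\rho^\ep:=\frac1\ep\sum q\int\mu(e,p)\,dv,\qquad
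-\Delta^*\psi_\ep=\frac R\ep\sum q\int\hat v_\vp\,\mu(e,p)\,dv ,
\end{equation}
with $\phi_\ep=0$ on $\partial\Omega$. Their limit is the Grad-Shafranov equation
\begin{equation}\label{GS}
-\Delta^*\psi=R^2P'(\psi).
\end{equation}
We fix an axisymmetric solution $\psi\in C^\infty(\overline\Omega)$ such that
\begin{equation}\label{confined}
\psi<0\ \text{ on }\partial\Omega,\qquad \Omega_p:=\{\psi>0\}\ne\emptyset,\qquad \nabla\psi\ne0\ \text{ on }\{\psi=0\}.
\end{equation}
Thus the plasma $\Omega_p$ is separated from the wall by a vacuum. We put
\[
B^0=\nabla\psi\times\nabla\vp+I\nabla\vp,\qquad b=B^0/|B^0|,\qquad Y=B^0/|B^0|^2 .
\]
Throughout the paper, $(\phi_\ep,\psi_\ep)$ is a family of smooth solutions of \eqref{equil} such that, as $\ep\to0$,
\begin{equation}\label{family}
\psi_\ep\to\psi\ \text{ in }W^{2,4}(\Omega),\qquad \phi_\ep\to0\ \text{ in }H^1(\Omega)\cap C(\overline\Omega),\qquad \rho^\ep\to0\ \text{ in }L^2(\Omega).
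\end{equation}
Appendix \ref{app} shows that such a family exists whenever $\psi$ is a nondegenerate solution of \eqref{GS}. Confined steady states in other settings are constructed in \cite{Web}.

\subsection{Spaces and operators}

Let $w_\ep=-\mu_e(e,p)$ and $\cO_\ep=\{(x,v):w_\ep>0\}$. For small $\ep$, the momenta in $\cO_\ep$ are uniformly bounded and the positions lie in any prescribed neighborhood of $\overline{\Omega_p}$. From now on $(f,E,B)$ denotes a perturbation. It satisfies Maxwell's equations and
\begin{equation}\label{lin}
(\partial_t+D)f=\frac q\ep w_\ep\,\hat v\cdot E-R\mu_p\,(E+\hat v\times B)_\vp ,\qquad
D=\hat v\cdot\nabla_x+\frac q\ep(E^\ep+\hat v\times B^\ep)\cdot\nabla_v .
\end{equation}
The right side vanishes off $\cO_\ep$, and we take $f$ to vanish there too. No boundary condition is then needed for the particles. We write the linearized Vlasov, Amp\`ere and Faraday equations as $\partial_tU=\A_{\ep,n}U$ for $U=(f^\pm,E,B)$, in the Hilbert space $\mathcal X_\ep$ with norm
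\[
\|U\|_{\mathcal X_\ep}^2=\sum\iint_{\cO_\ep}\frac{|f|^2}{w_\ep}\,dv\,dx+\|E\|^2+\|B\|^2 .
\]
A \emph{growing mode} is an eigenvector of $\A_{\ep,n}$ whose eigenvalue satisfies $\re\lb>0$. It automatically obeys $\dv E=\rho$, $\dv B=0$, and $B\cdot\nu=0$ on the wall.

Next we describe the limit problem. Let $\V=H_0(\curl;\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the norm $(\|A\|^2+\|\curl A\|^2)^{1/2}$, and let
\[
\V_0=\{A\in\V:\ A\cdot B^0=0\text{ in }\Omega_p\}.
\]
For $A\in\V_0$ the \emph{displacement} is $\xi=Y\times A$, so that $A=\xi\times B^0$ in $\Omega_p$. The fluid energy is
\begin{equation}\label{WF}
W_F[A]=\int_\Omega\Big\{|\curl A|^2-P''(\psi)R^2|A_\vp|^2-inP'(\psi)\,Y\cdot(A\times\bar A)\Big\}dx .
\end{equation}
This is the ideal MHD energy of plasma and vacuum without its compression term; see Lemma \ref{lem-comp}.

Put $w=-\mu_e(\jv,\psi(x))$ and $\cO=\{w>0\}$. A function is \emph{gyrotropic} if it depends only on $x$, $\varrho=|v|$ and $u=v\cdot b$. Let $\cH$ be the space of pairs $g=(g^+,g^-)$ of gyrotropic functions with $\|g\|_\cH^2=\sum\iint w|g|^2\,dv\,dx<\infty$. Define
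\begin{equation}\label{ops}
\begin{aligned}
\Dp&=\frac1\jv\Big\{u\,b\cdot\nabla_x+\frac12(\varrho^2-u^2)(\dv b)\,\partial_u\Big\},\qquad
\J g=\sum q\int\frac u\jv\,wg\,dv,\\
S[A]&=\frac1{2\jv}\Big\{(\varrho^2-u^2)\dv\xi-(3u^2-\varrho^2)\,\xi\cdot(b\cdot\nabla)b\Big\}.
\end{aligned}
\end{equation}
The operator $\Dp$ transports guiding centers along the field lines, and is skew-adjoint on $\cH$. The function $\J g$ is the parallel current. Let
\[
\K=\{k\in\dom\Dp:\ k\text{ is odd in }u,\ \J k=0\}.
\]
On $\V_0\times\K$ we consider the potential and kinetic energies
\begin{equation}\label{WM}
\W[A,k]=W_F[A]+\|S[A]-\Dp k\|_\cH^2,\qquad
\M[A,k]=\|A\|^2+\int_{\Omega_p}\varkappa|\xi|^2dx+\|k\|_\cH^2 ,
\end{equation}
where $\varkappa=\frac13\sum\int w|v|^2dv$ is the enthalpy density. The same letters denote the associated Hermitian forms. Our key operator $\cL_n$ is the self-adjoint operator associated with $\W$ in the completion of $\V_0\times\K$ for the inner product $\M$. By Lemma \ref{lem-L}, it is bounded below and its negative spectrum is discrete. We set
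\[
\Lambda_n=\{\lb>0:\ -\lb^2\text{ is an eigenvalue of }\cL_n\},\qquad \gamma_n=\max(\Lambda_n\cup\{0\}).
\]
Finally, the \emph{Kruskal-Oberman energy} is
\begin{equation}\label{dW}
\delta W_n[A]=W_F[A]+\inf_{k\in\K}\|S[A]-\Dp k\|_\cH^2 .
\end{equation}
Without the constraint $\J k=0$, the infimum would be the squared norm of the average of $S[A]$ along guiding-center orbits, which is the term found in \cite{KO}. The constraint accounts for the parallel electric field, as in Kulsrud's version of the principle \cite{Kul}. It has no effect if the two species have the same mass and profile.

\subsection{Main results}

Our first result identifies the unstable spectrum in the limit.

\begin{theorem}\label{thm-main}
Assume \eqref{mu}, \eqref{confined} and \eqref{family}, and fix $n\in\mathbb Z$.

(i) For each $\gamma>\gamma_n$ there is $C$ such that $\|e^{t\A_{\ep,n}}\|\le Ce^{\gamma t}$ for all $t\ge0$ and all small $\ep$.

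(ii) Let $\gamma>0$, $\gamma\notin\Lambda_n$, and let $-\lb_1^2,\dots,-\lb_N^2$, with $\lb_l>0$ and $N\ge0$, be the eigenvalues of $\cL_n$ below $-\gamma^2$, repeated according to multiplicity. For small $\ep$, the spectrum of $\A_{\ep,n}$ in $\{\re\lb\ge\gamma\}$ consists of exactly $N$ eigenvalues, counted with algebraic multiplicity. They converge to $\lb_1,\dots,\lb_N$ as $\ep\to0$.

(iii) The electric fields of the corresponding growing modes, suitably normalized, converge weakly along subsequences to nonzero fields $A\in\V_0$, with $(A,k)$ an eigenvector of $\cL_n$ for some $k$.
\end{theorem}

Let $\gamma_{\ep,n}$ be the supremum of the growth rates $\re\lb$ of the growing modes of $\A_{\ep,n}$, or zero if there are none. The energy principle takes the following form.

\begin{theorem}\label{thm-principle}
Under the same assumptions, $\gamma_{\ep,n}\to\gamma_n$ as $\ep\to0$. In particular:

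(i) if $\delta W_n\ge0$ on $\V_0$, then $\gamma_{\ep,n}\to0$;

(ii) if $\delta W_n\not\ge0$, then for every small $\ep$ there is a growing mode with mode number $n$, and its growth rate tends to $\gamma_n>0$.
\end{theorem}

Thus $\delta W_n\ge0$ for all $n$ is necessary for stability at small Larmor radius. By Lemma \ref{lem-comp}, case (i) holds if the ideal MHD form $W_F$ is nonnegative, and case (ii) holds if the double-adiabatic energy of \cite{CGL} takes a negative value.

The third result shows that axisymmetric criteria cannot decide the stability of a tokamak. A precise statement is in Section \ref{sec-ex}.

\begin{theorem}\label{thm-ex}
Let the vessel have minor radius $1$ and large major radius. Let $r_0\in(e^{-1/2},1)$, $n\ge1$ and $r_0^2<n\mathsf q_0<1$. There are equilibria, with plasma radius close to $r_0$ and edge safety factor close to $\mathsf q_0$, such that for all small $\ep$:

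(i) there is no axisymmetric growing mode;

(ii) there is a growing mode with mode number $n$, whose growth rate is bounded below independently of $\ep$.
\end{theorem}

For $n=1$, the threshold $\mathsf q_0=1$ is the Kruskal-Shafranov limit on the plasma current.

These theorems are linear, and they are not uniform in $n$. They do not exclude modes whose growth rates tend to zero with $\ep$, such as tearing and drift modes, nor modes whose wavelength tends to zero with $\ep$. Also, $RB^0_\vp$ is constant because distributions of the form $\mu(e,p)$ carry no poloidal current. Subject to \eqref{confined}, there is no restriction on the aspect ratio, the shape of the flux surfaces, or the presence of rational surfaces.

In Section 2 we reduce the linearized system to an equation for the vector potential. The shift of $f$ and the inversion of $\lb+D$ used there come from \cite{LS1,NS2}. The resulting form is not Hermitian. The main observation is Lemma \ref{lem-forms}: the form is the sum of a coercive part, which contains all the singular terms, and a part that is compact \emph{uniformly in} $\ep$. This holds even though $\V$ is not compactly embedded in $L^2$. Section 3 treats the limit operator, and Section 4 passes to the limit. There we test against functions annihilated by the gyration, as in \cite{FS}, and use the splitting into even and odd parts that goes back to Antonov \cite{Ant}. The self-adjoint structure of the limit is known formally; see \cite{Kul,Ram}. Sections 5 and 6 deduce stability and instability, in the spirit of collectively compact approximation \cite{Ans}. Section 7 contains the examples.

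\section{The linearized system}

\subsection{The Vlasov operator}

Write $D=T+\frac q\ep\Gamma$, where
\[
T=\hat v\cdot\nabla_x-q\nabla\phi_\ep\cdot\nabla_v,\qquad \Gamma=(\hat v\times B^\ep)\cdot\nabla_v .
\]
The vector field $D$ is smooth and divergence-free, and it annihilates $e$ and $p$. Its flow preserves $\cO_\ep$, which has compact closure in $\Omega\times\RR^3$, so the flow is complete there. Hence $D$ is skew-adjoint in $L^2(\cO_\ep)$ with either weight $w_\ep$ or $1/w_\ep$, and it commutes with functions of $(e,p)$. The space $C_c^\infty(\cO_\ep)$ is dense and invariant under the flow, so it is a core. Consequently $\dom D$ consists of all $g$ in the space whose distributional derivative $Dg$ is in the space. We write
\[
\langle g,g'\rangle_\ep=\sum\iint w_\ep\,g\,\overline{g'}\,dv\,dx,\qquad \|g\|_\ep^2=\langle g,g\rangle_\ep .
\]
For $\re\lb>0$, skew-adjointness gives
\begin{equation}\label{normal}
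\|(\lb+D)^{-1}g\|_\ep=\|(\bar\lb-D)^{-1}g\|_\ep\le\|g\|_\ep/\re\lb .
\end{equation}

By \eqref{mu}, the function $\mu_p/\sqrt{-\mu_e}$, extended by zero, is continuous. So by \eqref{family} the functions $\mu_p$, $\sqrt{w_\ep}$ and $\mu_p/\sqrt{w_\ep}$ are bounded, and they converge uniformly to their values at $(e,p)=(\jv,\psi)$. We shall also use
\begin{equation}\label{gradmu}
\nabla_v[\mu(e,p)]=-w_\ep\hat v+q\ep R\mu_pe_\vp
\end{equation}
and
\begin{equation}\label{ceps}
\sum\frac q\ep\int\hat v\,\mu_p(e,p)\,dv=c_\ep Re_\vp,\qquad c_\ep\to P''(\psi)\ \text{ uniformly}.
\end{equation}
Here \eqref{ceps} follows from parity in $v$ and Taylor expansion in $q\ep Rv_\vp$.

The domain of $\A_{\ep,n}$ is given by $f\in\dom D$, $E\in\V$ and $\curl B\in L^2$.

\begin{lemma}\label{lem-group}
$\A_{\ep,n}$ generates a group, and $\|e^{t\A_{\ep,n}}\|\le e^{C_0|t|}$ with $C_0$ independent of $\ep$ and $n$.
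\end{lemma}

\begin{proof}
The Vlasov and Maxwell operators are skew-adjoint. The terms $\frac q\ep w_\ep\hat v\cdot E$ and $-j$ together form a skew-symmetric operator on $\mathcal X_\ep$, bounded for fixed $\ep$. The last term of \eqref{lin} is uniformly bounded because $\mu_p^2/w_\ep\le C$.
\end{proof}

\subsection{Reduction to the vector potential}

For $\re\lb>0$ and $A\in\V$, let
\begin{equation}\label{h}
h[A]=\frac q\ep(\lb+D)^{-1}(\hat v\cdot A),\qquad
\|A\|_\lb^2=\|A\|^2+|\lb|^{-2}\|\curl A\|^2+\|h[A]\|_\ep^2 .
\end{equation}
For fixed $\ep$ and $\lb$ this norm is equivalent to that of $\V$. Define $\fa_\ep(\lb)=\fp+\fk$ by
\begin{equation}\label{forms}
\begin{aligned}
\fp[A,A']&=\lb^2(A,A')+(\curl A,\curl A')+\lb\Big\langle h[A],\frac q\ep\hat v\cdot A'\Big\rangle_\ep,\\
\fk[A,A']&=-\int c_\ep R^2A_\vp\overline{A'_\vp}\,dx+in\sum\iint\mu_p\,h[A]\;\hat v\cdot\overline{A'}\,dv\,dx .
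\end{aligned}
\end{equation}
A computation in cylindrical components gives
\begin{equation}\label{cartan}
\curl A\times Re_\vp=inA-\nabla(RA_\vp).
\end{equation}
In particular, $A\mapsto RA_\vp$ is bounded from $\V$ into $H^1_0(\Omega)$.

\begin{lemma}\label{lem-red}
Let $\re\lb\ge\gamma>0$ and $Z=(Z_f,Z_E,Z_B)\in\mathcal X_\ep$. Put $Z'=Z_f-\lb^{-1}R\mu_p(\hat v\times Z_B)_\vp$. The solutions of $(\lb-\A_{\ep,n})U=Z$ are exactly the triples
\begin{equation}\label{recon}
\begin{gathered}
E=-\lb A,\qquad B=\curl A+\lb^{-1}Z_B,\\
f=\mu_pRA_\vp-(\lb w_\ep+iq\ep n\mu_p)h[A]+(\lb+D)^{-1}Z',
\end{gathered}
\end{equation}
where $A\in\V$ solves $\fa_\ep(\lb)[A,A']=\ell_Z(A')$ for all $A'\in\V$, with
\[
\ell_Z(A')=-(Z_E,A')-\lb^{-1}(Z_B,\curl A')+\sum\frac q\ep\iint\hat v\cdot\overline{A'}\;(\lb+D)^{-1}Z'\,dv\,dx .
\]
Moreover,
\begin{equation}\label{redbounds}
|\ell_Z(A')|\le C_\gamma\|Z\|_{\mathcal X_\ep}\|A'\|_\lb,\qquad
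\|U\|_{\mathcal X_\ep}\le C_\gamma\big(|\lb|\,\|A\|_\lb+\|Z\|_{\mathcal X_\ep}\big).
\end{equation}
\end{lemma}

\begin{proof}
With $A=-E/\lb$, Faraday's law is the formula for $B$. By \eqref{cartan},
\[
R(E+\hat v\times\curl A)_\vp=-(\lb+D)(RA_\vp)+in\,\hat v\cdot A .
\]
So the Vlasov equation becomes
\[
(\lb+D)(f-\mu_pRA_\vp)=-\Big(\frac q\ep\lb w_\ep+in\mu_p\Big)\hat v\cdot A+Z',
\]
which is equivalent to the formula for $f$. Insert these formulas into the weak form of Amp\`ere's law,
\[
(\lb E+j-Z_E,A')=(B,\curl A'),
\]
and use \eqref{ceps}. The result is the equation for $A$. Conversely, that equation implies $\curl B\in L^2$ and Amp\`ere's law.

To bound the last term of $\ell_Z$, move the resolvent onto $\frac q\ep\hat v\cdot A'$ and use the equality in \eqref{normal}. To bound $U$, note that $q\ep\mu_ph[A]=(\lb+D)^{-1}(\mu_p\hat v\cdot A)$ has norm at most $C\|A\|/\gamma$ for the weight $1/w_\ep$. The other terms are immediate.
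\end{proof}

\subsection{Coercivity and compactness}

Each $A\in\V$ splits as $A=A_\circ+\nabla\chi$, where $\chi\in H^1_0(\Omega)$ and $\dv A_\circ=0$. Both parts have mode number $n$. Put
\[
|A|_*=\|A_\circ\|+\|\chi\| .
\]
The divergence-free fields in $H_0(\curl;\Omega)$ embed compactly in $L^2$ \cite{ABDG}. Therefore
\begin{equation}\label{star}
A_l\rightharpoonup0\ \text{ in }\V\quad\Longrightarrow\quad|A_l|_*\to0 .
\end{equation}

\begin{lemma}\label{lem-forms}
For $\re\lb>0$ and $A,A'\in\V$, with $C$ independent of $\ep$ and $\lb$:

(i) $\re\big(\lb^{-1}\fp[A,A]\big)=\re\lb\,\|A\|_\lb^2$;

(ii) $|\fk[A,A']|\le C\|A\|_\lb\|A'\|$;

(iii) $|\fk[A,A']|\le C(1+|\lb|)\|A\|_\lb|A'|_*$.
\end{lemma}

\begin{proof}
Let $h=h[A]$. Since $\frac q\ep\hat v\cdot A=(\lb+D)h$ and $D$ is skew-adjoint, (i) follows. Part (ii) follows from $|\mu_p|\le C\sqrt{w_\ep}$.

For (iii), write $A'=A'_\circ+\nabla\chi'$. By (ii), only the gradient needs attention. In the first term of $\fk$ it contributes $R(\nabla\chi')_\vp=in\chi'$, which is controlled by $\|\chi'\|$. In the second term we have $\hat v\cdot\nabla\chi'=D\chi'$, and we integrate by parts:
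\[
\sum\iint\mu_ph\,\overline{D\chi'}
=\sum\iint\mu_p\Big(\lb h-\frac q\ep\hat v\cdot A\Big)\overline{\chi'}
=\lb\sum\iint\mu_ph\,\overline{\chi'}-\int c_\ep RA_\vp\overline{\chi'} .
\]
This is legitimate because $(\mu_p/w_\ep)\chi'\in\dom D$ for the weight $w_\ep$. The factor $1/\ep$ has been absorbed by \eqref{ceps}, and the right side is at most $C(1+|\lb|)\|A\|_\lb\|\chi'\|$.
\end{proof}

\begin{lemma}\label{lem-high}
For $\re\lb>0$, the form $\fa_\ep(\lb)$ defines a Fredholm operator of index zero on $\V$. The spectrum of $\A_{\ep,n}$ in this half-plane consists of isolated eigenvalues of finite algebraic multiplicity. For each $\gamma>0$ there is $L_\gamma$, independent of $\ep$, such that
\[
\|(\lb-\A_{\ep,n})^{-1}\|\le C_\gamma\qquad\text{if }\re\lb\ge\gamma\text{ and }|\lb|\ge L_\gamma .
\]
\end{lemma}

\begin{proof}
By (i) and the Lax-Milgram theorem, $\fp$ is an isomorphism from $\V$ to its dual. By (iii) and \eqref{star}, $\fk$ is compact. If $|\lb|\re\lb\ge2C$, then (i) and (ii) give
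\[
\re\big(\lb^{-1}\fa_\ep(\lb)[A,A]\big)\ge\tfrac12\re\lb\,\|A\|_\lb^2 .
\]
For such $\lb$ the form is invertible. If also $\re\lb\ge\gamma$, the solution in Lemma \ref{lem-red} obeys $|\lb|\,\|A\|_\lb\le C_\gamma\|Z\|_{\mathcal X_\ep}$, and the resolvent bound follows from \eqref{redbounds}. The assertion about the spectrum follows from Lemma \ref{lem-red} and the analytic Fredholm theorem.
\end{proof}

\section{The guiding-center system}

\subsection{Gyroaverages}

The average of $v\otimes v$ over rotations of $v$ about $b$ is
\begin{equation}\label{vv}
u^2\,b\otimes b+\tfrac12(\varrho^2-u^2)(\mathrm{Id}-b\otimes b).
\end{equation}
It follows that, for gyrotropic $\zeta$, the gyroaverage of $\hat v\cdot\nabla_x\zeta$ (the derivative at fixed $v$) is $\Dp\zeta$. Likewise, for smooth $\xi\perp b$, the gyroaverage of $\hat v\cdot\nabla_x(v\cdot\xi)$ is $S[A]$. Since
\[
\dv\xi=A\cdot\curl Y-Y\cdot\curl A,
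\]
the map $S:\V_0\to\cH$ is bounded. Its values are even in $u$.

The vector field $\Dp$ is divergence-free for the measure $2\pi\varrho\,d\varrho\,du\,dx$. It conserves $\varrho$, $\psi$ and $(\varrho^2-u^2)/|B^0|$. So its flow is complete on the open set $\{w>0,\ |u|<\varrho\}$, and $\Dp$ is skew-adjoint on $\cH$. The space $\C$ of pairs of smooth functions with compact support in that set is a core. Note that $\Dp$ reverses the parity in $u$.

\subsection{Test functions}

The limit equations will first be obtained for smooth test functions. The next two lemmas show that there are enough of them.

\begin{lemma}\label{lem-dense}
The fields $A\in\V\cap C_c^\infty(\Omega)$ such that $A\cdot B^0=0$ in a neighborhood of $\overline{\Omega_p}$ are dense in $\V_0$.
\end{lemma}

\begin{proof}
We may ignore the mode number, since projection onto the $n$th Fourier mode preserves the other properties. By a partition of unity there are two cases. If $A$ vanishes near $\overline{\Omega_p}$, approximate it by fields in $C_c^\infty(\Omega)$ and multiply them by a fixed cutoff.

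Otherwise $A$ is supported in a small ball in $\Omega$ centered at a point of $\overline{\Omega_p}$. The function $A\cdot B^0$ vanishes in $\Omega_p$, whose boundary is smooth. So there is a mollifier $\eta_\delta$, with support shifted in the direction of the outer normal, such that $\eta_\delta*(A\cdot B^0)$ vanishes near $\overline{\Omega_p}$. By Friedrichs' commutator lemma,
\[
r_\delta:=B^0\cdot(\eta_\delta*A)-\eta_\delta*(B^0\cdot A)\to0\quad\text{in }H^1 .
\]
Hence $A_\delta=\eta_\delta*A-r_\delta Y$ converges to $A$ in $H(\curl)$, and $A_\delta\cdot B^0=\eta_\delta*(A\cdot B^0)$.
\end{proof}

An integration by parts for smooth $A$, followed by this lemma, gives
\begin{equation}\label{weakS}
\iint(v\cdot\xi)\,\hat v\cdot\nabla_x\bar\zeta\,dv\,dx=-\iint S[A]\,\bar\zeta\,dv\,dx,\qquad A\in\V_0,\quad \zeta\in\C .
\end{equation}

\begin{lemma}\label{lem-core}
$\K\cap\C$ is dense in $\K$ for the graph norm of $\Dp$.
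\end{lemma}

\begin{proof}
Functions of $\psi$ commute with $\Dp$ and $\J$. So we may suppose that $k\in\K$ is supported in $\{\psi\ge2\sigma\}$ for some $\sigma>0$. Take odd $k_l\in\C$, supported in $\{\psi\ge\sigma\}$, which converge to $k$ in the graph norm. Then $\J k_l\to0$ in $L^2$. Furthermore,
\[
\dv(b\,\J k_l)=\sum q\int w\,\Dp k_l\,dv
\]
converges in $L^2$, necessarily to zero. Therefore $b\cdot\nabla\J k_l\to0$ in $L^2$.

The set $\cO$ has a nonempty fiber over each point of $\Omega_p$. So there is an axisymmetric odd pair $\omega$ of smooth compactly supported functions with $\J\omega=1$ on $\{\psi\ge\sigma\}$: take $qu$ times a nonnegative even cutoff with large enough support, and normalize. Then $k_l-(\J k_l)\omega$ belongs to $\K\cap\C$. It converges to $k$ in the graph norm, because
\[
\Dp\big((\J k_l)\omega\big)=\frac u\jv(b\cdot\nabla\J k_l)\,\omega+(\J k_l)\Dp\omega\to0 .\qedhere
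\]
\end{proof}

\subsection{Properties of $\cL_n$}

\begin{lemma}\label{lem-L}
The form $\W$ is closed and bounded below relative to $\M$. For each $\gamma>0$, the spectrum of $\cL_n$ below $-\gamma^2$ consists of finitely many eigenvalues of finite multiplicity. An eigenvector $(A,k)$ with a negative eigenvalue has $A\ne0$.
\end{lemma}

\begin{proof}
The space $\V_0\times\K$ is complete for the norm of $\V$ and the graph norm of $\Dp$. Since $S$ is bounded,
\[
\|\curl A\|^2+\|S[A]-\Dp k\|_\cH^2+\gamma^2\M[A,k]
\]
is the square of an equivalent norm. The other two terms of $\W$ are bounded by $C\|A\|^2$, which proves the first assertion.

These two terms are also compact forms on $\V$. For the one containing $RA_\vp$ this follows from \eqref{cartan}. For the other, let $\tilde Y=P'(\psi)Y$ and $A'=A'_\circ+\nabla\chi'$. Then
\[
\int\tilde Y\cdot(A\times\overline{A'})\,dx=\int\Big\{\tilde Y\cdot(A\times\overline{A'_\circ})-\dv(\tilde Y\times A)\,\overline{\chi'}\Big\}dx ,
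\]
which is at most $C\|A\|_\V|A'|_*$. Thus $\W+\gamma^2\M$ has finite negative index. Finally, $\W[0,k]\ge0$.
\end{proof}

The next lemma records the classical comparison with the fluid theories \cite{KO,RR}. Let $J^0=\curl B^0$ and $\Theta=\frac19\sum\int w(v\cdot\hat v)^2dv$. For nonrelativistic particles, $\Theta$ reduces to $\frac53P$.

\begin{lemma}\label{lem-comp}
For $A\in\V_0$ and $Q=\curl A$,
\[
W_F[A]=\int_\Omega|Q|^2dx+\int_{\Omega_p}\big\{(\xi\cdot\nabla P)\dv\bar\xi-\bar\xi\cdot(J^0\times Q)\big\}dx\ \le\ \delta W_n[A].
\]
If $A=\Xi\times B^0$ in $\Omega_p$ for a smooth field $\Xi$ of mode number $n$, then
\begin{equation}\label{CGL}
\delta W_n[A]\le W_F[A]+\int_{\Omega_p}\Theta\Big\{|\dv\Xi|^2+\frac95\Big|b\cdot(b\cdot\nabla)\Xi-\frac13\dv\Xi\Big|^2\Big\}dx .
\end{equation}
\end{lemma}

\begin{proof}
We have $J^0=P'Re_\vp$, and $RA_\vp=-\xi\cdot\nabla\psi$ in $\Omega_p$. By \eqref{cartan}, the second integrand is
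\[
P'\dv\big(\bar\xi\,(\xi\cdot\nabla\psi)\big)+inP'\,\bar\xi\cdot A .
\]
Integrating by parts gives \eqref{WF}. The lower bound for $\delta W_n$ is clear.

For \eqref{CGL} take $k=-u\,(b\cdot\Xi)$. By neutrality $\J k=0$, since $\int wu^2\jv^{-1}dv=\int\mu\,dv$. The function $S[A]-\Dp k$ is the gyroaverage of $\hat v\cdot\nabla_x(v\cdot\Xi)$. By \eqref{vv} it equals
\[
(v\cdot\hat v)\Big\{\frac13\dv\Xi+\frac{3u^2-\varrho^2}{2\varrho^2}\Big(b\cdot(b\cdot\nabla)\Xi-\frac13\dv\Xi\Big)\Big\}.
\]
On each sphere $|v|=\varrho$, the factor $(3u^2-\varrho^2)/(2\varrho^2)$ has mean zero and mean square $1/5$.
\end{proof}

\section{The limit of small Larmor radius}

For $F\in L^2(\Omega)$, the limit problem is to find $(A,k)\in\V_0\times\K$ such that
\begin{equation}\label{limit}
(\W+\lb^2\M)\big[(A,k),(A',k')\big]=(F,A')\qquad\text{for all }(A',k')\in\V_0\times\K .
\end{equation}
If $\re\lb>0$, then $-\lb^2\notin[0,\infty)$. So \eqref{limit} has a unique solution unless $\lb\in\Lambda_n$.

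\begin{proposition}\label{prop}
Let $\ep\to0$ along a sequence, and let $\lb_\ep\to\lb$ with $\re\lb>0$. Suppose that $A_\ep\in\V$, that $\|A_\ep\|_{\lb_\ep}$ is bounded, and that
\begin{equation}\label{approx}
\big|\fa_\ep(\lb_\ep)[A_\ep,A']-(F,A')\big|\le\delta_\ep\|A'\|_{\lb_\ep}\qquad\text{for all }A'\in\V,
\end{equation}
where $\delta_\ep\to0$. Then along a subsequence $A_\ep\rightharpoonup A$ in $\V$, and $(A,k)$ solves \eqref{limit} for some $k$. If $A=0$, then $\|A_\ep\|_{\lb_\ep}\to0$ along this subsequence.
\end{proposition}

\begin{proof}
Let $h_\ep=h[A_\ep]$, so that
\begin{equation}\label{heq}
(\lb_\ep+T)h_\ep+\frac q\ep\Gamma h_\ep=\frac q\ep\hat v\cdot A_\ep\qquad\text{in }\cO_\ep .
\end{equation}
Pass to a subsequence along which $A_\ep$ converges weakly in $\V$, and $\sqrt{w_\ep}h_\ep$, extended by zero, converges weakly in $L^2$. On $\cO$, write the second limit as $\sqrt w\,h$. The functions $\sqrt{w_\ep}$ and $\mu_p/\sqrt{w_\ep}$ converge uniformly to limits that vanish off $\cO$. Hence $h_\ep\rightharpoonup h$ in $L^2_{loc}(\cO)$, and
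\begin{equation}\label{weak}
\iint w_\ep h_\ep\sigma_\ep\to\iint wh\sigma,\qquad\iint\mu_p(e,p)h_\ep\sigma_\ep\to\iint\mu_p(\jv,\psi)h\sigma
\end{equation}
whenever $\sigma_\ep\to\sigma$ in $L^2$ on sets of bounded $v$. Put $b_\ep=B^\ep/|B^\ep|$. By \eqref{family}, $B^\ep\to B^0$ and $b_\ep\to b$ both uniformly and in $H^1$.

\medskip\noindent\emph{Step 1: the leading order.}
Multiply \eqref{heq} by $q\ep$ and let $\ep\to0$. In the sense of distributions on $\cO$,
\[
(\hat v\times B^0)\cdot\nabla_vh=\hat v\cdot A .
\]
The gyroaverage of this equation is $u\,(A\cdot b)=0$. So $A\in\V_0$. Since $(\hat v\times B^0)\cdot\xi=-\hat v\cdot A$, we conclude that
\begin{equation}\label{hg}
h=g-v\cdot\xi\qquad\text{with }g\in\cH .
\end{equation}
Write $g=g_{ev}+k$, where $g_{ev}$ is even and $k$ is odd in $u$.

\medskip\noindent\emph{Step 2: the parallel current.}
For $\chi\in C_c^\infty(\Omega_p)$, take $A'=\ep\chi b_\ep$ in \eqref{approx}. Then $A'\to0$ in $\V$, and $\|A'\|_{\lb_\ep}$ is bounded by \eqref{normal}. Only the last term of $\fp$ survives in the limit, and it gives
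\[
\lb\sum q\iint wh\,\frac u\jv\,\bar\chi\,dv\,dx=0 .
\]
Neither $v\cdot\xi$ nor $g_{ev}$ contributes to this integral. Thus $\J k=0$.

\medskip\noindent\emph{Step 3: the motion along field lines.}
Let $k'\in\C$ with $\J k'=0$. Regard $\zeta=wk'$ as a function of $(x,\varrho,u)$, and put $\zeta_\ep(x,v)=\zeta(x,|v|,v\cdot b_\ep(x))$. These functions are supported in a fixed compact subset of $\cO$, and
\[
\Gamma\zeta_\ep=0,\qquad\sum q\int\hat v\,\zeta_\ep\,dv=b_\ep\,\J k'=0 .
\]
So if we multiply \eqref{heq} by $\bar\zeta_\ep$, integrate, and sum over the species, both singular terms vanish exactly. By \eqref{family}, $T\zeta_\ep\to\hat v\cdot\nabla_x\zeta$ in $L^2$. We obtain
\[
\sum\iint h\,(\lb\bar\zeta-\hat v\cdot\nabla_x\bar\zeta)\,dv\,dx=0 .
\]
By \eqref{hg} and \eqref{weakS}, this reads
\begin{equation}\label{gc}
\langle\lb g-S[A],k'\rangle_\cH=\langle g,\Dp k'\rangle_\cH .
\end{equation}
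Every even $k'\in\C$ has $\J k'=0$. For such $k'$, \eqref{gc} says that $\langle\lb g_{ev}-S[A],k'\rangle_\cH=\langle k,\Dp k'\rangle_\cH$. For odd $k'$ both sides of this last identity vanish. As $\C$ is a core, it follows that $k\in\dom\Dp$ and
\begin{equation}\label{even}
\lb g_{ev}=S[A]-\Dp k .
\end{equation}
In particular $k\in\K$. For $k'\in\K\cap\C$, \eqref{gc} and \eqref{even} give
\begin{equation}\label{odd}
\lb^2\langle k,k'\rangle_\cH-\langle S[A]-\Dp k,\Dp k'\rangle_\cH=0 .
\end{equation}
By Lemma \ref{lem-core}, this holds for all $k'\in\K$.

\medskip\noindent\emph{Step 4: the motion across field lines.}
Let $A'$ be as in Lemma \ref{lem-dense}. Choose an axisymmetric cutoff $\theta\in C_c^\infty(\Omega)$ that equals one near $\overline{\Omega_p}$ and is supported where $A'\cdot B^0=0$. Put
\[
\xi'=\theta\,Y\times A',\qquad A'_\ep=A'+\xi'\times(B^\ep-B^0).
\]
Then $A'_\ep\to A'$ in $\V$. For small $\ep$ we have $A'_\ep=\xi'\times B^\ep$ at every position occupied by $\cO_\ep$. Hence
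\begin{equation}\label{key}
\frac q\ep\hat v\cdot A'_\ep=-\frac q\ep\Gamma(v\cdot\xi')=(T-D)(v\cdot\xi')\qquad\text{in }\cO_\ep .
\end{equation}
Note that $T(v\cdot\xi')=\hat v\cdot\nabla_x(v\cdot\xi')-q\nabla\phi_\ep\cdot\xi'$ converges in $L^2$ to $\hat v\cdot\nabla_x(v\cdot\xi')$. By \eqref{key},
\[
h[A'_\ep]=-v\cdot\xi'+(\lb_\ep+D)^{-1}(\lb_\ep+T)(v\cdot\xi').
\]
Thus $\|A'_\ep\|_{\lb_\ep}$ is bounded, and $\fa_\ep(\lb_\ep)[A_\ep,A'_\ep]\to(F,A')$ by \eqref{approx}. We now compute the same limit term by term.

By \eqref{key}, the skew-symmetry of $D$, and \eqref{heq},
\begin{equation}\label{three}
\Big\langle h_\ep,\frac q\ep\hat v\cdot A'_\ep\Big\rangle_\ep
=\langle h_\ep,T(v\cdot\xi')\rangle_\ep-\lb_\ep\langle h_\ep,v\cdot\xi'\rangle_\ep+\Big\langle\frac q\ep\hat v\cdot A_\ep,v\cdot\xi'\Big\rangle_\ep .
\end{equation}
By \eqref{gradmu} and an integration by parts in $v$, the last term equals
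\[
\int_\Omega\Big\{\rho^\ep A_\ep\cdot\overline{\xi'}+RA_{\ep,\vp}\;\overline{\xi'}\cdot\sum\int v\,\mu_p(e,p)\,dv\Big\}dx .
\]
It tends to zero, since $\rho^\ep\to0$ in $L^2$ and the limit of $\mu_p$ is even in $v$. For the other two terms we use \eqref{weak} and \eqref{hg}. The function $v\cdot\xi$ is odd in $v$, and $v\cdot\xi'$ has zero gyroaverage. So \eqref{three} converges to
\[
\langle g_{ev},S[A']\rangle_\cH+\lb\int\varkappa\,\xi\cdot\overline{\xi'}\,dx .
\]

In the second term of $\fk$, the part $g$ does not contribute to the limit, because $A'\perp b$ in $\Omega_p$. Since $\sum\int\mu_p(\jv,\psi)\,v\otimes\hat v\,dv=P'(\psi)\,\mathrm{Id}$, that term converges to
\[
-in\int P'\,\xi\cdot\overline{A'}\,dx=-in\int P'\,Y\cdot(A\times\overline{A'})\,dx .
\]
The remaining terms converge by \eqref{ceps} and the weak convergence of $A_\ep$. Using \eqref{even}, we arrive at
\begin{equation}\label{perp}
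\lb^2\Big\{(A,A')+\int\varkappa\,\xi\cdot\overline{\xi'}\,dx\Big\}+W_F[A,A']+\langle S[A]-\Dp k,S[A']\rangle_\cH=(F,A').
\end{equation}
By Lemma \ref{lem-dense}, this holds for all $A'\in\V_0$. The sum of \eqref{odd} and \eqref{perp} is \eqref{limit}.

\medskip\noindent\emph{Step 5: compactness.}
Suppose that $A=0$. Then $|A_\ep|_*\to0$ by \eqref{star}. Taking $A'=A_\ep$ in \eqref{approx} and using Lemma \ref{lem-forms} (i) and (iii), we find
\[
\re\lb_\ep\,\|A_\ep\|_{\lb_\ep}^2\le C\big(|A_\ep|_*+|(F,A_\ep)|+\delta_\ep\big)\to0 .\qedhere
\]
\end{proof}

\section{Linear stability}

\begin{lemma}\label{lem-res}
Let $K$ be a compact subset of $\{\re\lb>0\}\setminus\Lambda_n$. For small $\ep$ and all $\lb\in K$,
\begin{equation}\label{infsup}
\|A\|_\lb\le C_K\sup_{A'\ne0}\frac{|\fa_\ep(\lb)[A,A']|}{\|A'\|_\lb}\qquad(A\in\V),
\end{equation}
and $\|(\lb-\A_{\ep,n})^{-1}\|\le C_K$.
\end{lemma}

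\begin{proof}
If \eqref{infsup} fails, there are sequences $\ep\to0$, $\lb_\ep\to\lb\in K$ and $A_\ep$ that satisfy \eqref{approx} with $F=0$ and $\|A_\ep\|_{\lb_\ep}=1$. Since $\lb\notin\Lambda_n$, the limit in Proposition \ref{prop} is zero. So $\|A_\ep\|_{\lb_\ep}\to0$ along a subsequence, a contradiction.

By \eqref{infsup} the form is injective, and by Lemma \ref{lem-high} it is invertible. The resolvent bound follows from \eqref{redbounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (i)]
Let $\gamma>\gamma_n$. By Lemmas \ref{lem-high} and \ref{lem-res}, the resolvent of $\A_{\ep,n}$ is bounded on $\{\re\lb\ge\gamma\}$ by a constant $M$ that is independent of small $\ep$. We use the quantitative Gearhart-Pr\"uss theorem \cite[Proposition 2.1]{HS}. It states that if a semigroup on a Hilbert space has norm at most $e^{C_0t}$, and its resolvent is bounded by $M$ on $\{\re\lb\ge\gamma\}$ with $\gamma<C_0$, then its norm is at most $(1+2M(C_0-\gamma))e^{\gamma t}$. Lemma \ref{lem-group} supplies $C_0$, which we may take larger than $\gamma$.
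\end{proof}

\section{Linear instability}

It remains to produce the eigenvalues and to count them. We shall remove them by adding a damping term of finite rank, and then compare the two operators.

\begin{lemma}\label{lem-count}
Let $\lb_0\in\Lambda_n$, and let $d$ be the multiplicity of the eigenvalue $-\lb_0^2$ of $\cL_n$. For each sufficiently small $r>0$ and all small $\ep$, the eigenvalues of $\A_{\ep,n}$ in $|\lb-\lb_0|<r$ have total algebraic multiplicity $d$.
\end{lemma}

\begin{proof}
Let $(A_l,k_l)$, $1\le l\le d$, be an $\M$-orthonormal basis of the eigenspace. By Lemma \ref{lem-L} the fields $A_l$ are linearly independent, so the matrix $\mathbb G=[(A_l,A_{l'})]$ is invertible. Put
\[
Z_l=(0,A_l,0)\in\mathcal X_\ep,\qquad \A_\ep^\flat U=\A_{\ep,n}U-\sum_l\langle U,Z_l\rangle_{\mathcal X_\ep}Z_l .
\]

We claim that, for some $r>0$ and all small $\ep$, the operator $\A^\flat_\ep$ has no eigenvalue in $|\lb-\lb_0|\le r$. Otherwise there are eigenvalues $\lb_\ep\to\lb_0$ along a sequence $\ep\to0$. By Lemma \ref{lem-red}, the potentials of the eigenvectors are nonzero and satisfy
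\[
\fa_\ep(\lb_\ep)[A_\ep,A']=-\lb_\ep\sum_l(A_\ep,A_l)(A_l,A') .
\]
Normalize $\|A_\ep\|_{\lb_\ep}=1$, and pass to a subsequence with $A_\ep\rightharpoonup A$. Proposition \ref{prop} applies with $F=-\lb_0\sum_l(A,A_l)A_l$. Testing \eqref{limit} with $(A_l,k_l)$ gives $(F,A_l)=0$ for every $l$. Hence $F=0$, and $(A,A_l)=0$ for every $l$. But $F=0$ implies that $A$ lies in the span of the $A_l$. Thus $A=0$, and the last assertion of the proposition contradicts the normalization. This proves the claim.

Now consider the determinant
\[
\Delta_\ep(\lb)=\det\Big[\delta_{ll'}+\big\langle(\lb-\A_{\ep,n})^{-1}Z_l,Z_{l'}\big\rangle_{\mathcal X_\ep}\Big].
\]
It is meromorphic for $\re\lb>0$ and tends to one as $\lb\to+\infty$. By the Weinstein-Aronszajn formula \cite[Theorem IV.6.2]{Kato}, its order at a point equals the algebraic multiplicity of that point for $\A_\ep^\flat$ minus its algebraic multiplicity for $\A_{\ep,n}$. In view of the claim, it suffices to show that $\Delta_\ep$ has winding number $-d$ on the circle $|\lb-\lb_0|=r$.

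For $\lb\notin\Lambda_n$, let $\mathcal R(\lb)F$ be the first component of the solution of \eqref{limit}. By the spectral theorem, near $\lb_0$ we have
\[
\mathcal R(\lb)F=\frac1{\lb^2-\lb_0^2}\sum_l(F,A_l)A_l+\text{a holomorphic term}.
\]
For $Z=(0,F,0)$ we have $\ell_Z(A')=-(F,A')$. By \eqref{infsup}, Proposition \ref{prop} and the uniqueness of the limit, the electric field of $(\lb-\A_{\ep,n})^{-1}Z$ converges weakly to $\lb\mathcal R(\lb)F$. Therefore $\Delta_\ep$ converges pointwise, in a punctured neighborhood of $\lb_0$, to
\[
\Delta_0(\lb)=\det\Big[\frac\lb{\lb^2-\lb_0^2}\,\mathbb G^2+\text{a holomorphic matrix}\Big].
\]
By Lemma \ref{lem-res} and Vitali's theorem, the convergence is locally uniform there. The function $\Delta_0$ has a pole of order exactly $d$ at $\lb_0$. For small $r$ it has no other pole or zero in the closed disk. Its winding number is $-d$, and so is that of $\Delta_\ep$ for small $\ep$.
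\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (ii), (iii)]
Surround the points $\lb_1,\dots,\lb_N$ by arbitrarily small disks. By Lemmas \ref{lem-high} and \ref{lem-res}, for small $\ep$ there is no spectrum in $\{\re\lb\ge\gamma\}$ outside these disks. Lemma \ref{lem-count} counts the eigenvalues inside them. This proves (ii). For (iii), normalize a growing mode by $\|A_\ep\|_{\lb_\ep}=1$ and apply Proposition \ref{prop} with $F=0$. The limit is nonzero, and $E_\ep=-\lb_\ep A_\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-principle}]
The convergence $\gamma_{\ep,n}\to\gamma_n$ follows from Theorem \ref{thm-main} (ii). By Lemma \ref{lem-L}, $\gamma_n>0$ if and only if $\W$ takes a negative value. By \eqref{dW}, this happens if and only if $\delta W_n$ does.
\end{proof}

\section{Examples}\label{sec-ex}

Let $P$ be smooth and nondecreasing, and let it vanish exactly for $s\le0$. Fix $e_*>\max m_\pm$ and set
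\begin{equation}\label{product}
\mu^\pm(e,p)=G^\pm(e)P(p),\qquad G^\pm(e)=c_\pm\exp\Big(-\frac1{e_*-e}\Big)\ \text{ for }e<e_*,
\end{equation}
with $G^\pm=0$ for $e\ge e_*$. The constants $c_\pm>0$ are chosen so that the plasma is neutral and has pressure $P$. The Landau-Kolmogorov inequality on the half-line $(-\infty,s]$ gives $P'\le CP^{3/4}$ on bounded sets. Also $G\le C|G'|$ on bounded sets. So \eqref{mu} holds with $\vartheta=3/4$.

\subsection{Stable modes}

For axisymmetric perturbations there is a simple condition that excludes growing modes altogether, whatever the toroidal field.

\begin{lemma}\label{lem-axi}
Suppose that the form $\int_\Omega\{R^{-2}|\nabla\alpha|^2-P''(\psi)|\alpha|^2\}dx$ is positive definite on the axisymmetric functions in $H^1_0(\Omega)$. Then for small $\ep$ there is no growing mode with $n=0$.
\end{lemma}

\begin{proof}
By \eqref{ceps}, the form remains positive when $P''(\psi)$ is replaced by $c_\ep$. For $n=0$, \eqref{cartan} gives $|\curl A|\ge R^{-1}|\nabla(RA_\vp)|$. Hence $\|\curl A\|^2+\fk[A,A]\ge0$, and $\fk[A,A]$ is real. By Lemma \ref{lem-forms} (i), $\re(\lb^{-1}\fa_\ep(\lb)[A,A])\ge\re\lb\,\|A\|^2$. Now apply Lemma \ref{lem-red} with $Z=0$.
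\end{proof}

\subsection{Unstable modes}

Let $\Omega=\{(R-a)^2+z^2<1\}$, and let $(r,\theta)$ be polar coordinates for $y=(R-a,z)$ in the unit disk $\mathbb D$. Let $\Pi$ be a smooth nondecreasing function that vanishes exactly on $(-\infty,0]$. Let $\Psi(r)$ be a smooth radial solution of $-\Delta\Psi=\Pi'(\Psi)$ in $\overline{\mathbb D}$, with $\Psi(0)>0$ and $\Psi(r_0)=0$ for some $r_0<1$. We write $J(r)=\Pi'(\Psi(r))$ for the current profile, and assume that
\begin{equation}\label{pos}
-\Delta-\Pi''(\Psi)\quad\text{is positive definite on }H^1_0(\mathbb D).
\end{equation}

Such data exist for every $r_0\in(e^{-1/2},1)$. Indeed, take $J$ smooth and nonincreasing, equal to one for $r\le r_0-\delta$, and positive exactly for $r<r_0$. Solve $-\Delta\Psi=J$ with $\Psi(r_0)=0$. Define $\Pi$ by $\Pi(0)=0$ and $\Pi'(\Psi)=J$, extending $\Pi'$ by constants. For $\alpha\in H_0^1(\mathbb D)$ we have $\int_0^{2\pi}|\alpha(r,\theta)|^2d\theta\le\log(1/r)\int_{\mathbb D}|\nabla\alpha|^2$. Therefore
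\[
\int_{\mathbb D}\Pi''(\Psi)|\alpha|^2dy\le\Big(\int_0^1\frac{|J'|}{|\Psi'|}\,r\log\frac1r\,dr\Big)\int_{\mathbb D}|\nabla\alpha|^2dy .
\]
As $\delta\to0$, the factor in parentheses tends to $2\log(1/r_0)<1$. This gives \eqref{pos}.

Now put $P(s)=\Pi(s/a)$, $\psi=a\tilde\psi$ and $I=\tau a^2$ with $\tau>0$, and use the profiles \eqref{product}. Equation \eqref{GS} becomes
\[
-\Delta_y\tilde\psi+\frac1R\partial_{y_1}\tilde\psi=\frac{R^2}{a^2}\,\Pi'(\tilde\psi).
\]
By \eqref{pos} and the implicit function theorem, for large $a$ it has a smooth solution with boundary value $\Psi(1)<0$, and $\tilde\psi\to\Psi$ in $C^3(\overline{\mathbb D})$ as $a\to\infty$. Since $\Psi'(r_0)<0$, condition \eqref{confined} holds. By \eqref{pos}, so does the hypothesis of Lemma \ref{lem-axi}. Appendix \ref{app} therefore provides a family of equilibria satisfying \eqref{family}. In the limit $a\to\infty$, the safety factor is
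\[
\mathsf q(r)=\frac{\tau r}{|\Psi'(r)|}.
\]
Any value of $\mathsf q(r_0)>0$ can be obtained by the choice of $\tau$. So the next result contains Theorem \ref{thm-ex}.

\begin{theorem}\label{thm-kink}
Assume \eqref{pos}, and let $n\ge1$ satisfy $r_0^2<n\mathsf q(r_0)<1$. For each sufficiently large $a$ we have $\gamma_n>0$. For all small $\ep$, depending on $a$, the equilibrium has no axisymmetric growing mode, but it has a growing mode with mode number $n$ whose growth rate tends to $\gamma_n$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-axi} and Theorem \ref{thm-principle}, it suffices to find $A\in\V_0$ with $\delta W_n[A]<0$. We use a toroidal version of the rigid helical displacement of the classical theory \cite{Sh}. Let $\Phi=re^{i\theta+in\vp}$ and
\[
\Xi=\frac{R^2}a\nabla\vp\times\nabla\Phi=\frac{iR}a(e_R+ie_z)e^{in\vp}.
\]
Then
\[
\Xi\times B^0=\tau a\nabla\Phi+a\,\alpha_a\nabla\vp,\qquad\alpha_a=-\frac{R^2}{a^2}B^0\cdot\nabla\Phi .
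\]
As $a\to\infty$, the function $\alpha_a$ converges, in $C^1$ with respect to $y$, to
\[
\alpha_\infty=-i\beta(r)e^{i\theta+in\vp},\qquad\beta=n\tau r+\Psi' .
\]

Fix $r_1\in(r_0,1)$ with $r_1^2<n\mathsf q(r_1)<1$. For large $a$ we have $\Omega_p\subset\{r<r_1\}$. Let $\alpha_*$ be the continuous function that equals $\alpha_\infty$ for $r\le r_1$, is harmonic in $y$ for $r_1<r<1$, and vanishes at $r=1$. Let $\eta(r)$ be a cutoff that equals one for $r\le r_1$ and vanishes near $r=1$. Define
\[
A=\tau a\nabla(\eta\Phi)+a\,\alpha\nabla\vp,\qquad\alpha=\alpha_*+\eta(\alpha_a-\alpha_\infty).
\]
This field equals $\Xi\times B^0$ for $r\le r_1$, and it belongs to $\V_0$. The three terms of \eqref{WF} are given by
\[
\begin{gathered}
|\curl A|^2=\frac{a^2}{R^2}|\nabla_y\alpha|^2,\qquad
P''R^2|A_\vp|^2=\Pi''(\tilde\psi)\,|\Xi\cdot\nabla\tilde\psi|^2\to J'\Psi',\\
-inP'\,Y\cdot(A\times\bar A)=-inP'\,B^0\cdot(\Xi\times\bar\Xi)=2n\tau\frac Ra\,\Pi'(\tilde\psi)\to2n\tau J .
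\end{gathered}
\]
Moreover $|\nabla\Xi|\le C/a$, and $\Theta$ is bounded independently of $a$. So the integrand in \eqref{CGL} is $O(a^{-2})$. It follows that
\[
\limsup_{a\to\infty}\frac{\delta W_n[A]}{4\pi^2a}\le\int_0^{r_1}\Big(\beta'^2+\frac{\beta^2}{r^2}-J'\Psi'+2n\tau J\Big)r\,dr+\frac{1+r_1^2}{1-r_1^2}\,\beta(r_1)^2 .
\]
To evaluate the right side, put $\iota=|\Psi'(r_1)|/r_1$. Then $\beta(r_1)=r_1(n\tau-\iota)$, $\int_0^{r_1}Jr\,dr=\iota r_1^2$, and
\[
\int_0^{r_1}\Big(\beta'^2+\frac{\beta^2}{r^2}\Big)r\,dr=\int_0^{r_1}(2n\tau-J)^2r\,dr-\beta(r_1)^2,\qquad
\int_0^{r_1}J'\Psi'r\,dr=\int_0^{r_1}J^2r\,dr .
\]
The right side therefore equals
\[
2r_1^2\,n\tau(n\tau-\iota)+\frac{2r_1^4}{1-r_1^2}(n\tau-\iota)^2
=\frac{2r_1^2\iota^2}{1-r_1^2}\big(n\mathsf q(r_1)-1\big)\big(n\mathsf q(r_1)-r_1^2\big),
\]
which is negative.
\end{proof}

\appendix
\section{Equilibria}\label{app}

In this appendix all functions are real and axisymmetric.

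\begin{proposition}
Assume \eqref{mu}, and let $\psi$ satisfy \eqref{GS} and \eqref{confined}. Suppose that $L=-\Delta^*-R^2P''(\psi)$, with the Dirichlet condition, has trivial kernel. Then for small $\ep$ there are smooth solutions of \eqref{equil}, with $\phi_\ep=0$ and $\psi_\ep=\psi$ on $\partial\Omega$, that satisfy \eqref{family}.
\end{proposition}

\begin{proof}
Let $\tilde t$ be the truncation of $t$ to $[-1,1]$. With $\mu$ evaluated at $(\jv+q\tilde t,\ s+q\ep Rv_\vp)$, put
\[
\mathcal N_\ep(R,t,s)=\sum q\int\mu\,dv,\qquad\mathcal I_\ep(R,t,s)=\frac R\ep\sum q\int\hat v_\vp\,\mu\,dv .
\]
For bounded $s$, the function $\mathcal N_\ep$ is bounded, Lipschitz, and nonincreasing in $t$. Taylor expansion and parity give
\[
|\mathcal N_\ep-\mathcal N_0|\le C\ep^2\,\mathbf 1_{\{s>-C\ep\}},\qquad|\mathcal I_\ep-R^2P'(s)|\le C(\ep+|t|).
\]
By \eqref{mu}, $\mathcal N_0=0$ at $t=0$, and $\partial_t\mathcal N_0<0$ there if $s>0$.

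Let $\mathcal B$ be the closed ball of small radius $\delta$ about $\psi$ in $C^1(\overline\Omega)$. By \eqref{confined}, the set $\{|\tilde\psi|\le\sigma\}$ has measure at most $C\sigma$, uniformly for $\tilde\psi\in\mathcal B$. By monotonicity, the problem
\[
-\ep^2\Delta\phi=\mathcal N_\ep(R,\phi,\tilde\psi),\qquad\phi|_{\partial\Omega}=0,
\]
has a unique solution, which depends continuously on $\tilde\psi\in\mathcal B$. Since $t\mathcal N_0\le0$, Kato's inequality gives $-\Delta|\phi|\le C$, and so $|\phi|\le C$. Multiplying the equation by $\phi$, we get
\begin{equation}\label{phi}
\|\nabla\phi\|^2+\ep^{-2}\int|\phi\,\mathcal N_0(\phi,\tilde\psi)|\,dx\le C\int_{\{\tilde\psi>-C\ep\}}|\phi|\,dx .
\end{equation}
On the set where $|\phi|\ge\sigma$ and $\tilde\psi\ge\sigma$, we have $|\phi\mathcal N_0|\ge c_\sigma>0$. By \eqref{phi} that set has measure at most $C\ep^2/c_\sigma$. Hence the right side of \eqref{phi} is at most $C(\sigma+\ep+\ep^2/c_\sigma)$. As $\sigma$ is arbitrary, it tends to zero as $\ep\to0$, uniformly on $\mathcal B$.

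Thus $\phi\to0$ in $H^1$. The mean value inequality for $|\phi|$, extended by zero, then shows that $\phi\to0$ uniformly. Since $|\mathcal N_0|\le C|\phi|$, \eqref{phi} also gives $\|\mathcal N_0\|=o(\ep)$. So $\ep^{-1}\mathcal N_\ep\to0$ in $L^2$.

Finally, consider the map
\[
\tilde\psi\mapsto\psi+L^{-1}\Big[\mathcal I_\ep(R,\phi,\tilde\psi)-R^2P'(\psi)-R^2P''(\psi)(\tilde\psi-\psi)\Big].
\]
The bracket is bounded by $C\|\tilde\psi-\psi\|_\infty^2+o(1)$. The operator $L^{-1}$ maps $L^4$ into $W^{2,4}$, which embeds compactly in $C^1$. For small $\delta$ and then small $\ep$, the map is therefore a continuous compact map of $\mathcal B$ into itself. Schauder's theorem gives a fixed point $\psi_\ep$, and
\[
\|\psi_\ep-\psi\|_{W^{2,4}}\le C\delta\|\psi_\ep-\psi\|_{W^{2,4}}+o(1).
\]
So $\psi_\ep\to\psi$ in $W^{2,4}$. The truncation is inactive for small $\ep$, and elliptic regularity shows that the solution is smooth.
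\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge and V. Girault, Vector potentials in three-dimensional non-smooth domains, Math. Methods Appl. Sci. 21 (1998).

\bibitem{Ans} P. M. Anselone, \emph{Collectively Compact Operator Approximation Theory and Applications to Integral Equations}, Prentice-Hall, 1971.

\bibitem{Ant} V. A. Antonov, Remarks on the problem of stability in stellar dynamics, Soviet Astron. 4 (1961).

\bibitem{BH} J. Ben-Artzi and T. Holding, Instabilities of the relativistic Vlasov-Maxwell system on unbounded domains, SIAM J. Math. Anal. 49 (2017).

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal and R. M. Kulsrud, An energy principle for hydromagnetic stability problems, Proc. Roy. Soc. London A 244 (1958).

\bibitem{Bos} M. Bostan, The Vlasov-Maxwell system with strong initial magnetic field: guiding-center approximation, Multiscale Model. Simul. 6 (2007).

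\bibitem{CIP} C. Cheverry, S. Ibrahim and D. Preissl, Uniform lifetime for classical solutions to the hot, magnetized, relativistic Vlasov Maxwell system, arXiv:2103.07773.

\bibitem{CGL} G. F. Chew, M. L. Goldberger and F. E. Low, The Boltzmann equation and the one-fluid hydromagnetic equations in the absence of particle collisions, Proc. Roy. Soc. London A 236 (1956).

\bibitem{FR} F. Filbet and L. M. Rodrigues, Asymptotics of the three dimensional Vlasov equation in the large magnetic field limit, arXiv:1811.09087.

\bibitem{FS} E. Fr\'enod and E. Sonnendr\"ucker, Homogenization of the Vlasov equation and of the Vlasov-Poisson system with a strong external magnetic field, Asymptot. Anal. 18 (1998).

\bibitem{Guo} Y. Guo, Stable magnetic equilibria in a symmetric collisionless plasma, Comm. Math. Phys. 200 (1999).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, From resolvent bounds to semigroup bounds, arXiv:1001.4171.

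\bibitem{HZ} J. Holmer and K. Z. Zhang, Split Hamiltonian structure for Vlasov-Maxwell equations and cylindrical pinch equilibria, arXiv:2611.29164.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{KO} M. D. Kruskal and C. R. Oberman, On the stability of plasma in static equilibrium, Phys. Fluids 1 (1958).

\bibitem{Kul} R. M. Kulsrud, MHD description of plasma, in \emph{Handbook of Plasma Physics}, vol. 1, North-Holland, 1983.

\bibitem{Lin} Z. Lin, Linear instability of Vlasov-Maxwell systems revisited: a Hamiltonian approach, Kinet. Relat. Models 15 (2022).

\bibitem{LS1} Z. Lin and W. A. Strauss, Linear stability and instability of relativistic Vlasov-Maxwell systems, Comm. Pure Appl. Math. 60 (2007).

\bibitem{LS2} Z. Lin and W. A. Strauss, A sharp stability criterion for the Vlasov-Maxwell system, Invent. Math. 173 (2008).

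\bibitem{MP} P. J. Morrison and D. Pfirsch, Free-energy expressions for Vlasov equilibria, Phys. Rev. A 40 (1989).

\bibitem{NS1} T. T. Nguyen and W. A. Strauss, Stability analysis of collisionless plasmas with specularly reflecting boundary, SIAM J. Math. Anal. 45 (2013).

\bibitem{NS2} T. T. Nguyen and W. A. Strauss, Linear stability analysis of a hot plasma in a solid torus, Arch. Ration. Mech. Anal. 211 (2014); arXiv:1308.1177.

\bibitem{Ram} J. J. Ramos, On the normal-mode frequency spectrum of kinetic magnetohydrodynamics, J. Plasma Phys. 81 (2015).

\bibitem{RR} M. N. Rosenbluth and N. Rostoker, Theoretical structure of plasma equations, Phys. Fluids 2 (1959).

\bibitem{Sh} V. D. Shafranov, Hydromagnetic stability of a current-carrying pinch in a strong longitudinal magnetic field, Soviet Phys. Tech. Phys. 15 (1970).

\bibitem{Web} J. Weber, Confined steady states of a relativistic Vlasov-Maxwell plasma in a long cylinder, arXiv:2002.02323.

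\bibitem{Zh} K. Z. Zhang, Linear stability analysis of the relativistic Vlasov-Maxwell system in an axisymmetric domain, SIAM J. Math. Anal. 51 (2019).

\end{thebibliography}

\end{document}
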